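\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Minimal flows on open $3$--manifolds]{A criterion for an open $3$--manifold to carry a minimal flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which open $3$--manifolds carry a smooth flow all of whose orbits are dense. Cutting an isolating block of the point at infinity along disks generated by the flow, we show that such a manifold, if its first Betti number is finite, is the interior of a compact manifold with a tame totally disconnected set removed. In the opposite direction, every closed orientable $3$--manifold carries such a flow once any nonempty set of this kind is removed; one point is enough. This answers the question for orientable manifolds whose first Betti number is zero. In particular, a contractible open $3$--manifold carries a minimal flow if and only if it is $\R^3$.
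\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be an open manifold, that is, a connected noncompact manifold without boundary. All flows in this paper are $C^\infty$. A flow on $W$ is \emph{minimal} if each of its orbits is dense, and the problem is to decide which manifolds carry one. For orientable open surfaces the answer is due to Beni\`ere \cite{beniere}: those that do not embed in the sphere. Nonorientable surfaces of finite genus are classified in \cite{eps}. In dimension three the problem is best known through its compact version, Gottschalk's conjecture that $\Sph^3$ carries no minimal flow (see \cite{kuperberg} for background). Open examples can be obtained by deleting suitable closed sets from linear or horocycle flows, but this reaches only special manifolds. We know of no earlier proof that some open $3$--manifold carries no minimal flow.

A minimal flow on $W$ extends to the one-point compactification, and the point at infinity is then an isolated invariant set. Le Calvez and Yoccoz \cite{lcy} exploited this for homeomorphisms of the plane. We combine it with an idea of S\'anchez-Gabites \cite{sg1,sg2}. An isolating block is a region $N$ which trajectories enter along one part $N^i$ of its boundary, leave along another part $N^o$, and touch only from the outside. He observed that an arc in $N^i$ whose points all leave $N$ sweeps out a disk, and used cuts along such disks to reduce $N$ to a ball under a cohomological hypothesis on the invariant set inside. If $N$ is a neighbourhood of infinity, cutting it along a disk is the same as attaching a $2$--handle to its complement. We shall see that, beyond a compact set, these cuts account for almost all the topology of $W$.

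One definition is needed before the statements. A closed subset $C$ of a boundaryless $3$--manifold is a \emph{tame dust} if $C=\bigcap C_m$, where each $C_m$ is a locally finite union of disjoint smooth closed balls, $C_{m+1}\subseteq \Int C_m$, and every nested sequence of these balls shrinks to a point. The empty set, finite sets and tame Cantor sets are examples.

\begin{theorem}\label{thm:1}
Let $W$ be an open $3$--manifold with finite first Betti number. If $W$ carries a minimal flow, then it is homeomorphic to $\Int Y-C$, where $Y$ is a compact $3$--manifold with no spheres in its boundary and $C$ is a tame dust in $\Int Y$. Moreover $\pi_1(W)\cong\pi_1(Y)$.
\end{theorem}

\begin{example}
The connected sum of infinitely many copies of $\R P^3$ along a ray has first Betti number zero, and its fundamental group is not finitely generated. It therefore carries no minimal flow.
\end{example}

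It is natural to ask how much of Theorem \ref{thm:1} can be reversed. When $Y$ is closed and orientable, all of it can.

\begin{theorem}\label{thm:2}
Let $Y$ be a closed, connected, orientable $3$--manifold and $C\subseteq Y$ a nonempty tame dust. Then $Y-C$ carries a minimal flow.
\end{theorem}

The main case is that of a single point, which can be rephrased as follows.

\begin{corollary}\label{cor:closed}
Every closed, connected, orientable $3$--manifold carries a smooth flow with exactly one rest point and all other orbits dense.
\end{corollary}

Pries \cite{pries} asked whether every compact manifold of dimension greater than two carries a flow that is minimal up to a small exceptional set (a pseudo-minimal flow), and conjectured that this is so in dimension three. For orientable manifolds, Corollary \ref{cor:closed} gives an exceptional set consisting of one point.

Together the two theorems give a criterion.

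\begin{theorem}\label{thm:3}
An orientable open $3$--manifold with first Betti number zero carries a minimal flow if and only if it is the complement of a tame dust in a rational homology sphere. In particular, a contractible open $3$--manifold carries a minimal flow if and only if it is homeomorphic to $\R^3$.
\end{theorem}

\begin{example}
The Whitehead manifold \cite{whitehead} is contractible and is not homeomorphic to $\R^3$. It carries no minimal flow, although it is homotopy equivalent to a manifold that does.
\end{example}

The proof of Theorem \ref{thm:2} draws on several known ideas. It starts from the suspension of a hyperbolic automorphism of the torus, and relies on Ghrist's theorem that this flow contains all links \cite{ghrist}. We change the manifold by twisting along annuli next to periodic orbits, as Goodman does for Anosov flows \cite{goodman}. Surgery near periodic orbits of a suspension is also used in \cite{jz}, for a different purpose. The flow we make minimal is not the suspension flow, however, but its stable foliation. The final limit, in which one open set at a time is spread over all orbits, is in the spirit of the approximation by conjugation method \cite{fk}.

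Section \ref{sec:prelim} fixes notation and states the results we quote. Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} are proved in Sections \ref{sec:1}, \ref{sec:2} and \ref{sec:3}. A short Section \ref{sec:end} records the cases we do not settle.

\section{Preliminary definitions}\label{sec:prelim}

\subsection{}
We write $p\cdot t$ for the image of $p$ under a flow at time $t$. A smooth oriented one-dimensional foliation consists of the orbits of a flow, namely that of its unit vector field for a complete metric. So to construct a minimal flow it is enough to construct such a foliation with dense leaves.

We use three classical facts. Homeomorphic smooth $3$--manifolds are diffeomorphic \cite{munkres}. The decomposition of a closed orientable $3$--manifold into prime summands is unique \cite{milnor}. Every closed, connected, orientable $3$--manifold is obtained from $\Sph^3$ by integral surgery on a link \cite{lickorish,wallace}.

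\subsection{}\label{sub:pattern}
If $C=\bigcap C_m$ is a tame dust in a closed connected manifold $Y$, the homeomorphism type of $Y-C$ depends only on $Y$ and on the pattern of inclusions among the balls. Indeed, given $C'=\bigcap C'_m$ with the same pattern, there is a diffeomorphism of $Y$ taking $C_1$ to $C'_1$. It can be modified inside the balls of $C_1$ so that it takes $C_2$ to $C'_2$, and so on. These maps stabilize on compact subsets of $Y-C$.

\subsection{}
By a \emph{block} for a flow on $W$ we mean a closed submanifold with corners $N\subseteq W$, of codimension zero and not necessarily compact, with the following property. Its boundary is the union of two compact surfaces $N^i$ and $N^o$ transverse to the flow, which meet along the corner $\partial N^i=\partial N^o$; the flow enters $N$ through $N^i$ and leaves it through $N^o$. Compare \cite{ce,sg1}.

For $p\in N$, let $t^i(p)\in[-\infty,0]$ and $t^o(p)\in[0,+\infty]$ be the endpoints of the maximal time interval about $0$ during which $p$ stays in $N$. By transversality both functions are continuous, and smooth where finite. We put $n^+=\{p\in N^i: t^o(p)=+\infty\}$.

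\subsection{}\label{sub:M}
Let $T=\R^2/\Z^2$, with origin $O$, and let $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Choose linear coordinates $(u,s)$ in which $L(u,s)=(\lambda u,\lambda^{-1}s)$ with $\lambda>1$, and the positive $u$--axis points into the first quadrant. We call the $u$--direction \emph{horizontal} and the $s$--direction \emph{vertical}. Both have irrational slope, so:
\begin{itemize}
\item[(K)] For every $c>0$, every sufficiently long horizontal segment in $T$ meets every vertical segment of length $c$. The same holds with the two directions exchanged.
\end{itemize}

Let $M$ be the quotient of $T\times\R$ by $\Lambda(x,\theta)=(Lx,\theta-1)$. Each point of $M$ has a unique representative with $\theta\in(0,1]$, and $\theta$ is called its \emph{level}. The suspension flow is $\phi_t(x,\theta)=(x,\theta+t)$. We foliate $M$ by the vertical lines in the levels, oriented by $s$. The word ``leaf'' will refer to this foliation or to those derived from it.

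Every periodic orbit of $\phi$ is framed by the horizontal direction. Let $\gamma_0$ be the orbit of $O$. It is well known that $M-\gamma_0$ is the complement of the figure-eight knot in $\Sph^3$.

\begin{lemma}\label{lem:meridian}
The horizontal push-off of $\gamma_0$ is a meridian of the figure-eight knot.
\end{lemma}

\begin{proof}
Take $p$ on the positive $u$--axis so that $p$ and $Lp$ lie in the open unit square. Let $t$ be the push-off through $p$, and let $x,y$ be the loops in $T-\{O\}$ given by the segments from $p$ to $p+(1,0)$ and $p+(0,1)$. Then $\pi_1(M-\gamma_0)$ is generated by $x,y,t$, with relations $t^{-1}xt=L_*x$ and $t^{-1}yt=L_*y$. Here $L_*$ uses the segment from $p$ to $Lp$ as a base path.

Reading crossings with the sides of the square shows that $L_*y$ is $xy$ or $yx$, and that $L_*x$ is a product of two letters $x$ and one letter $y$. Setting $t=1$ gives $x=1$ and then $y=1$. So Dehn filling along $t$ yields a simply connected manifold. For the figure-eight knot only the meridian does this \cite{bm}.
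\end{proof}

The last result we quote is the following.

\begin{theorem}[Ghrist]\label{thm:ghrist}
Every framed link in $\Sph^3$ is isotopic to a union of periodic orbits of $\phi$ in $M-\gamma_0\subseteq\Sph^3$, with their horizontal framings.
\end{theorem}

In the literature this is stated in terms of templates. Collapsing vertical segments carries the periodic orbits onto those of a template, with finitely many exceptions \cite{bw}, and turns the horizontal framing into the framing given by the template. This template contains every embedded orientable template as a subtemplate (\cite{ghrist}; see also \cite[Chapter 3]{ghs}). A framed link is a union of annuli, which can be joined by strips to form an orientable template. The exceptional orbits are avoided by realizing several split copies of the link.

\section{Proof of Theorem \ref{thm:1}}\label{sec:1}

The argument has three parts. We first construct a block $N$ that is a neighbourhood of infinity. The part of $N$ crossed by trajectories in finite time is a product over an open subset $G$ of $N^i$, and we show that $G$ has finitely many components. Finally we exhaust $G$, which exhausts $W$ by handles of index $2$ and $3$. Throughout this section $W$ is as in Theorem \ref{thm:1} and carries a minimal flow.

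\subsection{}
The block is defined by two Lyapunov functions, as in \cite{wy}.

\begin{lemma}\label{lem:block}
There is a block $N$ which contains no full orbit and such that $W_0=\overline{W-N}$ is compact and connected.
\end{lemma}

\begin{proof}
Let $B$ be a closed ball in $W$, and let $\chi\geq0$ be a smooth function that is positive exactly on $\Int B$. By minimality and compactness there is $\tau>0$ such that $p\cdot(-\tau,\tau)$ meets $\Int B$ for every $p\in B$. Take a smooth $w\colon[0,\infty)\to\R$ with $w'<0$ on $[0,\tau)$ and $w=0$ on $[\tau,\infty)$, and set
\[
f^{\pm}(p)=\int_0^\tau w(t)\,\chi(p\cdot(\pm t))\,dt .
\]
These functions are smooth and compactly supported, and $f^++f^->0$ on $B$. Integration by parts shows that the derivative of $f^\pm$ along the flow at a point $p\notin B$ is $\mp\int_0^\tau w'(t)\chi(p\cdot(\pm t))\,dt$. So outside $B$ the function $f^+$ increases strictly where it is positive, and $f^-$ decreases strictly where it is positive.

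Choose a regular value $(\epsilon^+,\epsilon^-)$ of $(f^+,f^-)$, with both entries positive and so small that
\[
N=\{f^+\leq\epsilon^+,\ f^-\leq\epsilon^-\}
\]
misses $B$. Then $N$ is a block, with $N^i=N\cap\{f^-=\epsilon^-\}$ and $N^o=N\cap\{f^+=\epsilon^+\}$. It contains no full orbit because every orbit meets $B$. The set $W_0=\{f^+\geq\epsilon^+\}\cup\{f^-\geq\epsilon^-\}$ is compact. Each of its points can be joined to $B$ within $W_0$ by following the flow forwards or backwards, so it is connected.
\end{proof}

At each point of $N$ at least one of $t^i,t^o$ is finite. Hence $\rho=\min(-t^i,t^o)$ is a finite continuous function on $N$, and it is proper because $\partial N$ is compact.

Put $G=N^i-n^+$. This is an open subset of $N^i$ containing $\partial N^i$. The function $t^o\colon G\to[0,\infty)$ is proper and vanishes exactly on $\partial N^i$. For $G'\subseteq G$ write
\[
\widehat{G'}=\bigcup_{p\in G'}p\cdot[0,t^o(p)] .
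\]

\begin{lemma}\label{lem:finite}
The surface $G$ has finitely many components.
\end{lemma}

\begin{proof}
Finitely many components meet the compact manifold $\partial N^i$. Let $G'$ be one that does not. Define $h_{G'}\colon W\to\R/\Z$ as $-t^i/(t^o-t^i)$ on $\widehat{G'}$ and as $0$ elsewhere.

We check that $h_{G'}$ is continuous. The set $\widehat{G'}$ is open in $N$, and the quotient equals $0$ or $1$ on $\widehat{G'}\cap\partial N$. Let $q$ be a point of the frontier of $\widehat{G'}$ in $N$. The times $t^i(q)$ and $t^o(q)$ cannot both be finite, since $q$ would then lie in the open set swept out by some other component of $G$. So exactly one is infinite, and the quotient tends to $0$ or $1$ at $q$.

Take a trajectory segment in $\widehat{G'}$ and close it up by a path in $W_0$. On this loop $h_{G'}$ has degree one, and the maps associated with the other components have degree zero. Therefore the number of components that miss $\partial N^i$ is at most the first Betti number of $W$.
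\end{proof}

\begin{proposition}\label{prop:handles}
The manifold $W$ is the union of compact submanifolds $W_1\subseteq W_2\subseteq\cdots$ such that $W_{k+1}$ is obtained from $W_k$ by adding a collar and finitely many handles of index $2$ and $3$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:finite} we can exhaust $G$ by compact surfaces $G_1\subseteq G_2\subseteq\cdots$, each a neighbourhood of the previous one, such that $G_1$ is a neighbourhood of $\partial N^i$ and each $G_k$ meets each component of $G$ in a nonempty connected set. Then $G_{k+1}$ is obtained from $G_k$ by adding a collar and handles of index $1$ and $2$.

Since $t^o$ is proper on $G$, there are numbers $0<\tau_1<\tau_2<\cdots$ tending to infinity with $t^o>2\tau_k$ on the closure of $G-G_k$ in $G$. Put
\[
W_k=W_0\cup\widehat{G_k}\cup\{\rho\leq\tau_k\}.
\]
This set consists of $W_0\cup\widehat{G_k}$ and two disjoint collars of height $\tau_k$, one over the rest of $N^i$ and one over the rest of $N^o$. It is a compact submanifold with corners, and the $W_k$ exhaust $W$.

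Let $S=\overline{G_{k+1}-G_k}$. The middle parts $p\cdot[\tau_k,t^o(p)-\tau_k]$ of the segments starting at points $p\in S$ form a copy of $S\times[0,1]$. It meets $W_k$ in $(S\times\{0,1\})\cup((S\cap G_k)\times[0,1])$. We pass from $W_k$ to $W_{k+1}$ by attaching this product and then lengthening the two remaining collars. A handle of index $j$ in $S$, multiplied by $[0,1]$, is attached as a handle of index $j+1$, and the proposition follows.
\end{proof}

The cores of the $2$--handles are the disks that the flow generates from arcs in $N^i-n^+$. They are the cutting disks of \cite{sg1}, seen from the other side of $\partial N$.

\subsection{}
The rest is topology.

\begin{proof}[Proof of Theorem \ref{thm:1}]
Refine the exhaustion of Proposition \ref{prop:handles} so that each step adds a collar on the whole boundary and at most one handle. Let $c_k$ be the sum of $(2-\chi(S))^2$ over the components $S$ of $\partial W_k$, where $\chi$ now denotes the Euler characteristic. This integer never increases. It decreases strictly whenever a $2$--handle is attached along a curve that bounds no disk in $\partial W_k$. After discarding finitely many terms, we may thus assume that every attaching curve bounds a disk. Each component of $\overline{W_{k+1}-W_k}$ is then a product $S\times[0,1]$, such a product with one open ball removed, or a ball.

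Form $Y$ from $W_1$ by gluing a ball to each boundary sphere and a collar $S\times[0,1]$ to each other boundary component $S$. By the description above, the inclusion $W_1\subseteq Y$ extends inductively to embeddings $W_k\subseteq\Int Y$ with the following property for $k\geq 2$. The closure of $Y-W_k$ is a disjoint union of the collars $S\times[1-1/k,1]$ and finitely many smooth balls of diameter less than $1/k$.

This embeds $W$ in $\Int Y$, with a closed complement $C$. Each ball at stage $k$ lies either in a ball or in a collar of the previous stage. In the second case, and for the balls of stage $1$, we say that the ball is born at stage $k$. Let $C_m$ be the union of all balls that occur $m$ stages after the birth of their ancestor. These balls are disjoint, and they form a locally finite family in $\Int Y$ because the collars shrink to $\partial Y$. Since $C=\bigcap C_m$, it is a tame dust.

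Finally, each inclusion $W_k\subseteq Y$ induces an isomorphism on $\pi_1$, and hence so does $W\subseteq Y$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:2}

By Section \ref{sec:1}, a minimal flow is built from a compact piece by joining more and more outgoing trajectories to incoming ones. Here we run this process forwards. To control it, we arrange that every stage is a copy of one foliated manifold.

\begin{definition}
Let $X$ be a manifold with an oriented one-dimensional foliation. A \emph{self-embedding} of $X$ is a smooth embedding $e\colon X\to X$ that sends each leaf into a leaf, preserving its orientation. The foliation is \emph{flexible} if for every nonempty open set $U\subseteq X$ there is a self-embedding $e$ such that $e(U)$ meets every leaf.
\end{definition}

\begin{proposition}\label{prop:flex}
If $Y$ is a closed, connected, orientable $3$--manifold, then $Y$ minus a point has a flexible foliation.
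\end{proposition}

Subsections \ref{sub:slit} to \ref{sub:proof} prove this, and Subsection \ref{sub:limit} deduces the theorem. In outline, we remove from $M$ a horizontal annulus $A$, which cuts all leaves into finite segments. The maps $\phi_n$ are self-embeddings of $M-A$, and they stretch horizontal segments until these meet all leaves. We correct $\phi_n$ so that it fixes some other annuli pointwise. We are then free to cut along those annuli and reglue, which turns $M-A$ into $Y$ minus a point.

\subsection{}\label{sub:slit}
By Theorem \ref{thm:ghrist} there are periodic orbits $\gamma_1,\ldots,\gamma_m$ in $M-\gamma_0\subseteq\Sph^3$ such that $Y$ is obtained from $\Sph^3$ by surgery on them, with coefficient $+1$ relative to the horizontal framings. Let $p_j$ be the period of $\gamma_j$, so $p_0=1$. Let $\cO\subseteq T$ be the finite $L$--invariant set corresponding to $\gamma_0,\ldots,\gamma_m$. Distinct periodic points of $L$ never lie on the same vertical line or on the same horizontal line.

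Choose $a>0$ such that the point $(u,s)=(-a,0)$ lies on no vertical line through a point of $\cO$. The same is then true of $(-\lambda a,0)$. Let $J\subseteq T$ be the horizontal segment $[-a,0]\times\{0\}$.

Follow the vertical line through $P\in\cO$ upwards and downwards until it next meets $J$. Both endpoints are interior points of $J$. Thicken this vertical segment to a closed rectangle $R_P$ of half-width $\epsilon$. For small $\epsilon$ we have:
\begin{itemize}
\item[(R1)] $R_P$ is embedded. It meets $J$ exactly in its top and bottom sides and, if $P=O$, in $[-\epsilon,0]\times\{0\}$.
\item[(R2)] The sets $R_P\cup L^{-1}R_{LP}$, for $P\in\cO$, are pairwise disjoint.
\item[(R3)] No $R_P$ contains $(-a,0)$ or $(-\lambda a,0)$.
\end{itemize}
Rescale $u$ and $s$ by constants so that each $R_P$ extends at least $100$ units from $P$ in all four directions.

On $R_P\times\R$ put $r=\lambda^\theta(u-u(P))$ and $h=\lambda^{-\theta}(s-s(P))$. These functions are invariant under $\Lambda$. Together with the time $\vartheta\in\R/p_j\Z$ along $\gamma_j$, normalized so that $\vartheta\equiv\theta$ modulo $1$, they are coordinates on disjoint solid tori $Q_j=\{|r|<20,\ |h|<2\}$ around the $\gamma_j$. In these coordinates
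\[
\phi_t(r,h,\vartheta)=(\lambda^tr,\lambda^{-t}h,\vartheta+t).
\]
In each level $\theta\in(0,1]$, the slice of $\bigcup Q_j$ around $P$ lies in both $R_P$ and $L^{-1}R_{LP}$.

Let $A\subseteq M$ be the image of the closed $\Lambda$--invariant set
\[
\bigcup_{n\in\Z}(\lambda^{-n}J)\times(n,n+1].
\]
It is a tame annulus in the horizontal cylinder through $\gamma_0$. One boundary component is $\gamma_0$. The other consists of the \emph{edge} $\{(-a,0)\}\times(0,1]$ and the \emph{step} $([-\lambda a,-a]\times\{0\})\times\{0\}$. The annulus $A$ meets $\bigcup Q_j$ only in the subset $\{h=0,\ r\leq0\}$ of $Q_0$.

Put $V_0=M-A$. Since $\lambda^{-n}J$ decreases with $n$, each $\phi_t$ with $t\geq0$ is a self-embedding of $V_0$.

\subsection{}\label{sub:reglue}
Let $H_0=\{h=0,\ 0<r\leq9\}\subseteq Q_0$, and let $H_j=\{h=0,\ 1\leq r\leq9\}\subseteq Q_j$ for $j\geq1$. Put $H=\bigcup H_j$ and $V^\circ=V_0-H$. We now reglue the two sides of $H$.

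Let $S_j=(-1,19)\times\R/p_j\Z$, with coordinates $(r,\vartheta)$. For each $j$ we define a surface $\Sigma_j$, an open subset $\Sigma_j'\subseteq\Sigma_j$, and two embeddings $b_j^\pm\colon S_j\to\Sigma_j$.

For $j\geq1$, let $\Sigma_j'=\Sigma_j=S_j$. Let $b_j^-$ be the identity and $b_j^+(r,\vartheta)=(r,\vartheta+\omega_j(r))$. Here $\omega_j$ is smooth, vanishes for $r\leq2$ and equals $\pm p_j$ for $r\geq8$. The sign is chosen below.

For $j=0$, let $\Sigma_0=\{z\in\mathbb{C}:|z|<20\}$. Let $g$ be a diffeomorphism of $\Sigma_0$ that preserves $\operatorname{Im}z$, is the identity for $|z|\geq9$, and equals $z\mapsto z+3$ for $|z|\leq2$. Put
\[
b_0^-(r,\vartheta)=(1+r)e^{2\pi\mathrm{i}\vartheta},\qquad b_0^+=g\circ b_0^- .
\]
The discs $D^-=\{|z|\leq1\}$ and $D^+=g(D^-)=\{|z-3|\leq1\}$ are disjoint. Let $\Sigma_0'=\Sigma_0-(D^-\cup D^+)$. This is the set of points covered by both $b_0^-(\{r>0\})$ and $b_0^+(\{r>0\})$.

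For every $j$, the set
\[
B_j=\bigl(b_j^-(S_j)\times(-2,0)\bigr)\cup\bigl(\Sigma_j'\times\{0\}\bigr)\cup\bigl(b_j^+(S_j)\times(0,2)\bigr)
\]
is open in $\Sigma_j\times(-2,2)$. We foliate it by the second coordinate. Attach $B_j$ to $V^\circ$ by identifying each point $(r,h,\vartheta)\in V^\circ\cap Q_j$ having $-1<r<19$ with $(b_j^-(r,\vartheta),h)$ if $h\leq0$, and with $(b_j^+(r,\vartheta),h)$ if $h\geq0$. The two rules agree near the points of $V^\circ$ where $h=0$.

The result is a smooth foliated manifold $V$. It is Hausdorff, because the points of $V-V^\circ$ have neighbourhoods whose traces on $V^\circ$ are as close to $\overline H$ as we wish. These new points lie in the transverse surfaces $\Sigma'_j\times\{0\}$. Hence:
\begin{equation}\label{eq:leaves}
\text{every leaf of $V$ contains a leaf of $V^\circ$.}
\end{equation}

\begin{lemma}\label{lem:top}
For a suitable choice of signs, $V$ is homeomorphic to $Y$ minus a point.
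\end{lemma}

\begin{proof}
Call a \emph{fin} a tame annulus in a $3$--manifold that meets the boundary exactly in one of its own boundary circles, the base. Deleting a fin has the same effect as deleting its base, up to a homeomorphism that is the identity on the boundary. This is the product with a circle of the corresponding fact for a segment in a half-plane.

Let $Q_*=\{-\frac12\leq r\leq12,\ |h|\leq1\}\subseteq Q_0$. The annulus $A$ meets $\partial Q_*$ in the circle $\kappa=\{r=-\frac12,\ h=0\}$, a horizontal push-off of $\gamma_0$. The open annulus $\partial Q_*-\kappa$ divides $V$ into two pieces.

The inner piece lies in $B_0$. It is the cylinder $\{|z|\leq13,\ |h|\leq1\}$ with two disjoint sets removed:
\[
\bigl(\{|z|<\tfrac12\}\times[-1,0)\bigr)\cup\bigl(D^-\times\{0\}\bigr),\qquad
\bigl(\{|z-3|<\tfrac12\}\times(0,1]\bigr)\cup\bigl(D^+\times\{0\}\bigr).
\]
Each is shaped like a nail. Removing the two shanks leaves a ball, and each head consists of a disk in the boundary of that ball together with a fin. So the inner piece is a ball minus two disjoint closed disks in its boundary. That is, it is $D^2\times(0,1)$, with boundary $\partial Q_*-\kappa$.

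The outer piece is obtained from $M-\Int Q_*$ by regluing along $H_1,\ldots,H_m$ and deleting a fin with base $\kappa$. Regluing along $H_j$ by a full twist is surgery on a push-off of $\gamma_j$, with coefficient $\pm1$ relative to the horizontal framing. Choose the signs so that all these coefficients are $+1$.

Thus $V$ is obtained by performing these surgeries, filling $\partial Q_*$ along $\kappa$, and deleting a meridian disk of the filling solid torus. By Lemma \ref{lem:meridian} the closed manifold so produced is $Y$. The complement of a tame disk is homeomorphic to the complement of a point.
\end{proof}

\subsection{}\label{sub:push}
We need to extend motions near $H$ to self-embeddings. Let $X$ be either $V_0$ or $V$, and let $X'$ be the open subset of $X$ corresponding to $\{-1<r<19,\ |h|<1\}\subseteq\bigcup Q_j$. Put
\[
\Theta=\{(x,\theta):0<\theta\leq1,\ x\in R_P\text{ for some }P\in\cO,\ -\tfrac12\leq r\leq12\}.
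\]
A point of $V_0$ is \emph{free} if its level lies in $(0,1)$ and it does not belong to $\Theta$. The free points form an open subset of $V^\circ$.

\begin{lemma}\label{lem:push}
Let $F_j^\pm$ be compactly supported smooth vector fields on $S_j$ whose $\vartheta$--components are nonnegative near $\{\vartheta\in\Z\}$. Regard $F_j^-$ and $F_j^+$ as fields with no $h$--component on the parts $h<0$ and $h>0$ of $X'$. Suppose that they extend to a smooth, forward complete field on $X'$.

Then this field extends to a forward complete field on $X$ whose time $t$ maps, for $t\geq0$, are self-embeddings. If the $F_j^\pm$ are supported in $\{-\frac12\leq r\leq12\}$, the extension can be chosen to vanish near any given free point.
\end{lemma}

\begin{proof}
Take a smooth function $\psi\geq0$, compactly supported in $(-1,1)$, with $\psi(\theta)+\psi(\theta-1)=1$ on $[0,1]$. On $R_P\times(-1,1)$ use the coordinates $(r,s,\theta)$. Consider the field with no $s$--component that equals $\psi(\theta)F_j^-$ for $s<s(P)$ and $\psi(\theta)F_j^+$ for $s>s(P)$, where $\gamma_j$ is the orbit of $P$. It vanishes near the vertical sides of $R_P$, and the top and bottom sides lie in the preimage of $A$. So its extension by zero is smooth on the preimage of $M-A$, away from the central segments $\{s=s(P)\}$.

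Add these fields over all $P$ and over all translates by powers of $\Lambda$. The sum descends to $M$. At a level $\theta\in(0,1]$ it has two terms, one with weight $\psi(\theta)$ supported in $\bigcup R_P$ and one with weight $\psi(\theta-1)$ supported in $\bigcup L^{-1}R_P$. By (R1) and (R2) it equals $F_j^\pm$ on $Q_j$ in the coordinates $(r,s,\theta)$.

In the coordinates $(r,h,\vartheta)$ there is an additional term $-(\log\lambda)\,d\vartheta(F_j^\pm)\,h\,\partial_h$. Subtract this term, multiplied by a cutoff function of $h$ that equals $1$ for $|h|\leq1$ and is supported in $|h|<2$. We obtain a smooth field $F$ on $X$ extending the given one. Its components transverse to the leaves are locally constant along the leaves, so its local flow preserves the oriented foliation.

It remains to prove forward completeness. Trajectories that enter $X'$ stay there and exist for all positive times. Outside $X'$ the field is bounded. So a trajectory that ceases to exist converges in $M$ to a point $q\in A$ outside $\{-1<r<19,\ |h|<1\}$. Near $q$ the field has no vertical component. The trajectory therefore lies in the local horizontal sheet containing $A$, and $q$ belongs to the edge or to the step. By (R3), $F$ vanishes near the closure of the edge. The step can only be approached from levels slightly above $0$, where $\theta$ is nondecreasing along $F$. Both cases are impossible.

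For the last assertion, let the free point have level $\theta_0$, and choose $\psi=1$ on a neighbourhood of $[0,\theta_0]$. Then at levels near $\theta_0$ the support of $F$ lies in $\Theta$.
\end{proof}

\begin{lemma}\label{lem:escape}
For every nonempty open set $U\subseteq V$ there is a self-embedding $e_1$ of $V$ such that some free point lies on a leaf that meets $e_1(U)$.
\end{lemma}

\begin{proof}
If $U$ contains a free point, take the identity. Otherwise $U$ has an open subset contained in $\Theta\cap V^\circ$. Slide it along the leaves. We may thus replace $U$ by an open subset of some $B_j$, consisting of points with $-\frac12\leq r\leq12$ and $0<|h|<1$. Let $(z,h)$ be one of them, with $z\in\Sigma_j$.

We shall find a compactly supported field $F$ on $\Sigma_j$ whose flow carries $z$ to the circle $r=14$. We then apply Lemma \ref{lem:push} with $X=V$, the fields $F_j^\pm=(b_j^\pm)^*F$, and zero fields near the other orbits. The image of $U$ will be an open set meeting $\{r=14,\ 0<|h|<1\}$, so it will contain free points.

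Suppose $j\geq1$. Take $F=\chi(r)(\partial_r+c\,\partial_\vartheta)$, where $c\geq\max|\omega_j'|$, and $\chi\geq0$ has compact support in $(-1,19)$ and is positive on $[-\frac12,14]$. The $\vartheta$--components of $F_j^-$ and $F_j^+$ are $c\chi$ and $(c-\omega_j')\chi$, and both are nonnegative.

Suppose $j=0$. We may assume that $z$ is not real. Consider the segment parallel to the imaginary axis that starts at $z$, leads away from the real axis, and ends on the circle $|z|=15$. This circle is $r=14$. Let $F$ be parallel to the segment and point away from the real axis, with support in a thin neighbourhood of the segment and no zeros on it.

Both $b_0^\pm$ send $\{\vartheta=0\}$ into the real axis, and each omits only a real point. So the $F_0^\pm$ have compact support and vanish near $\{\vartheta=0\}$. The functions $|z|$ and $|z-3|$ are nondecreasing along $F$, so $\Sigma_0'$ is forward invariant. The hypotheses of Lemma \ref{lem:push} therefore hold.
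\end{proof}

\subsection{}\label{sub:proof}
We can now show that $V$ is flexible.

\begin{proof}[Proof of Proposition \ref{prop:flex}]
Self-embeddings can be composed and send leaves into leaves. By Lemma \ref{lem:escape} it is therefore enough to treat a small connected open set $U$ of free points. The required map will be a composition $\phi_n\circ\sigma\circ k_n$.

\medskip
\noindent\fbox{Step 1} \emph{The contraction $k_n$.} Let $\zeta$ be a smooth function supported in $[-\frac12,12]$, with $\zeta(r)=-r$ on $[0,10]$. Apply Lemma \ref{lem:push} with $X=V_0$ and $F_j^\pm=\zeta(r)\partial_r$ for all $j$. After shrinking $U$, we may assume that the resulting field vanishes on $U$. Its time $n\log\lambda$ map $k_n$ is a self-embedding of $V_0$. It is the identity on $U$, and
\[
k_n(r,h,\vartheta)=(\lambda^{-n}r,h,\vartheta)\qquad\text{for }0<r<10,\ |h|<1 .
\]

\medskip
\noindent\fbox{Step 2} \emph{The stretching $\sigma$.} Choose $p=(x,\theta_0)\in U$ such that the vertical line through $x$ misses $\cO$. By (K), $x$ lies on a vertical segment whose two ends are interior points of $\lambda^{-3}J$. Thicken it to a thin embedded rectangle $R'$ that is disjoint from $\cO$ and has its top and bottom sides in $\lambda^{-3}J$.

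On $R'\times\R$ consider a function $\alpha(u)\beta(\theta)\geq0$. Here $\alpha$ is positive at $x$ and vanishes near the vertical sides of $R'$, while $\beta$ is supported in $(0,4)$ and positive on $[\theta_0,\theta_0+2]$. Extend it by zero and add its translates under $\Lambda$. For $\theta\leq4$ the top and bottom of $R'$ lie in the preimage of $A$. So we obtain a bounded smooth function $\mu\geq0$ on $V_0$, which is constant on leaves and vanishes near every $\gamma_j$.

In the level $\theta_0$ the support of $\mu$ has area at most four times that of $R'$. If $R'$ is thin enough, there is thus a point $p'\in U$ of level $\theta_0$ with $\mu(p')=0$.

The field $\mu\,\partial_\theta$ is forward complete on $V_0$ and its flow consists of self-embeddings. It fixes $p'$, and after some time it has advanced $p$ by more than $1$ in the $\theta$--direction. Let $\sigma$ be the corresponding map. Since $U$ is connected, the open set $\sigma(U)$ meets every level. By compactness there is $\ell>0$ such that $\sigma(U)$ contains a horizontal segment of length $\ell$ in each level $\theta\in(0,1]$. Also, for some $\eta\in(0,1)$, the map $\sigma$ is the identity on the part $\{|r|<\eta,\ |h|<\eta\}$ of each $Q_j\cap V_0$.

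\medskip
\noindent\fbox{Step 3} \emph{Passing to $V$.} Let $n$ be a common multiple of the periods $p_j$ with $10\lambda^{-n}<\eta$. Put $e=\phi_n\circ\sigma\circ k_n$, a self-embedding of $V_0$. By Steps 1 and 2,
\[
e(r,h,\vartheta)=(r,\lambda^{-n}h,\vartheta)\qquad\text{for }0<r<10,\ |h|<\eta .
\]
Thus $e$ fixes $H$ pointwise and, being injective, maps $V^\circ$ into itself. In each $B_j$, near the points of $V-V^\circ$, it reads $(z,h)\mapsto(z,\lambda^{-n}h)$. So it extends to a self-embedding of $V$.

\medskip
\noindent\fbox{Step 4} \emph{Meeting every leaf.} In each level $\theta\in(0,1]$, the complement of $V^\circ$ is contained in one fixed finite union of compact horizontal segments. Hence there is $c>0$ such that every leaf of $V^\circ$ contains a vertical segment of length $c$.

On the other hand, $e(U)=\phi_n(\sigma(U))$ is a subset of $V^\circ$ containing a horizontal segment of length $\lambda^n\ell$ in every level. By (K), it meets every leaf of $V^\circ$ when $n$ is large. By \eqref{eq:leaves} it then meets every leaf of $V$. So the foliation of $V$ is flexible, and Lemma \ref{lem:top} finishes the proof.
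\end{proof}

\subsection{}\label{sub:limit}
It remains to pass to the limit and to remove the rest of the dust.

\begin{proof}[Proof of Theorem \ref{thm:2}]
\emph{One point.} We construct copies $X_1,X_2,\ldots$ of $V$ and self-embeddings $X_k\to X_{k+1}$, which we regard as inclusions. At stage $k$ we choose a nonempty open set $U_k\subseteq X_k$. By Proposition \ref{prop:flex} we can then choose the inclusion so that $U_k$ meets every leaf of $X_{k+1}$. By a diagonal enumeration, we arrange that the $U_k$ include a basis for the topology of each copy.

The union $X_\infty$ is a smooth manifold with an oriented foliation. Every leaf of $X_{k+1}$ meets $X_k$, so every leaf of $X_\infty$ meets all the $X_k$. It therefore meets all the $U_k$, and is dense.

To identify $X_\infty$, let $Y_0$ be $Y$ minus an open ball. Every compact subset of $X_\infty$ lies in some $X_k$. So $X_\infty$ is exhausted by copies $K_1,K_2,\ldots$ of $Y_0$, each in the interior of the next. Capping off $K_{k+1}$ with a ball exhibits $Y$, up to orientation, as the connected sum of $Y$ and another closed manifold. By uniqueness of prime decompositions, that manifold is $\Sph^3$. Hence $K_{k+1}-\Int K_k\cong\Sph^2\times[0,1]$, and $X_\infty$ is diffeomorphic to $Y$ minus a point.

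\medskip
\emph{General $C$.} Fix a minimal flow on $Y-\{y\}$ and a countable basis $O_1,O_2,\ldots$ of this manifold. Compact orbit segments are nowhere dense, so the $\alpha$-- and $\omega$--limit sets of a point cannot both be empty. By minimality one of them is the whole manifold. It follows that the points whose forward and backward orbits both meet a given $O_k$ form a dense open set. By Baire's theorem, the points with both half-orbits dense form a residual set $\mathcal R$.

By Subsection \ref{sub:pattern} it is enough to construct a suitable tame dust $C'=\bigcap C_k'$ with the same pattern as $C$. We follow the usual construction of independent sets \cite{mycielski}. Choose one infinite nested sequence of balls in the pattern, and realize it by balls shrinking to $y$. Call all the other balls ordinary.

At stage $k$, place the centres of the ordinary balls inside their parents, at points of $\mathcal R$ lying on distinct orbits. This is possible because each orbit is meagre. Then take the balls of $C'_k$ disjoint, of diameter less than $1/k$, and so small that:
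\begin{itemize}
\item[(i)] both half-orbits of every point in an ordinary ball meet $O_1,\ldots,O_k$;
\item[(ii)] no orbit segment of duration at most $k$ joins two different ordinary balls.
\end{itemize}
Each point of $C'-\{y\}$ lies in an ordinary ball for all large $k$. So it has two dense half-orbits by (i), and by (ii) its orbit contains no other point of $C'$. The leaves of the foliation restricted to $Y-C'$ are thus full orbits or dense half-orbits. All of them are dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Take a vector field generating a minimal flow on $Y-\{y\}$. Multiply it by a positive function that decays so fast at $y$ that the product extends smoothly by zero.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}\label{sec:3}

Suppose that $W$ is orientable, has first Betti number zero, and carries a minimal flow. Write $W=\Int Y-C$ as in Theorem \ref{thm:1}. Then $Y$ is orientable and has first Betti number zero. By Poincar\'e--Lefschetz duality, the first Betti number of a compact orientable $3$--manifold is at least the sum of the genera of its boundary components. Since $\partial Y$ contains no spheres, it is empty, and $Y$ is a rational homology sphere.

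Conversely, if $W=Y-C$ with $Y$ a rational homology sphere, then $C$ is nonempty because $W$ is open. Theorem \ref{thm:2} provides a minimal flow.

Now let $W$ be contractible and carry a minimal flow. The manifold $Y$ above is then closed and simply connected, so it is $\Sph^3$ by Perelman's theorem \cite{mt}. By Alexander duality, $H_2(W)=0$ forces $C$ to be connected, hence a single point. Thus $W\cong\R^3$. The converse is the case $Y=\Sph^3$ of Theorem \ref{thm:2}. \qed

\section{The remaining cases}\label{sec:end}

For manifolds with finite first Betti number, Theorem \ref{thm:1} leaves two cases that Theorem \ref{thm:2} does not cover: $Y$ may have boundary, or it may be nonorientable. We do not know whether all such manifolds carry minimal flows. When the first Betti number is infinite, the surface $G$ of Section \ref{sec:1} may have infinitely many components, and we obtain no classification. Finally, the rest point in Corollary \ref{cor:closed} is essential to the construction, so nothing here decides Gottschalk's conjecture.

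\end{document}
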